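# Loewner energy and optimal regularity for β-ensembles on a Jordan curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how rough a Jordan curve may be for the large-$N$ partition function of the Coulomb gas on it to be given by the Loewner energy formula. For $\beta\neq2$ this formula was known only for very smooth curves. For $\beta\le2$ we prove that the normalized partition function converges exactly when the curve is a Weil–Petersson quasicircle and the test function lies in $H^{1/2}$. These conditions are necessary for every $\beta$, but they are not sufficient for any $\beta\ge4$. For every $\beta>0$ we find the sharp regularity exponent: the critical number of derivatives of the curve is $\max(3/2,\,2-2/\beta)$.

## I. Introduction

The strong Szegő theorem describes the fluctuations of $N$ charges on the unit circle at inverse temperature $\beta=2$. For real test functions it requires nothing beyond the finiteness of its own limit. One might expect the same when the circle is replaced by a Jordan curve $\Gamma$ and the temperature is arbitrary, that is, for

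$$Z_N(\Gamma,g)=\int_{\Gamma^N}\prod_{i<j}|x_i-x_j|^\beta\prod_{j=1}^N e^{g(x_j)}\,|dx_j| .\tag{1}$$

For $\beta=2$, Johansson [3] showed that the constant term of $\log Z_N(\Gamma,0)$ is a multiple of the Loewner energy of $\Gamma$. He also showed that the normalized partition function is bounded precisely for the curves of finite energy, the Weil–Petersson quasicircles. The formula for general $\beta$ was predicted in [3] and by Wiegmann and Zabrodin [4]. Courteaut and Johansson [5] proved it for curves and test functions with many derivatives, and Johansson and Wolfs [6] have recently added an external potential. These works leave two questions open. Does the Weil–Petersson characterization survive for $\beta\ne2$? How much regularity does the formula need?

In this paper we show that the characterization holds for $\beta\le2$ and fails for $\beta\geq4$, and we find the optimal regularity exponent for all $\beta$.

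Our approach has a parallel in the work of Cunden, Mezzadri and Vivo [1]. For a one-cut gas on the line, the covariances of the power traces depend only on the support. They can therefore be collected in one generating function and transferred to a reference ensemble. If $\Phi$ maps the complement of the support conformally onto the exterior of the unit disc, their generating function can be rewritten as

$$\frac2\beta\,z\zeta\,\partial_z\partial_\zeta\log\frac{\Phi(1/z)-\Phi(1/\zeta)}{1/z-1/\zeta}.$$

This is a generating function of Grunsky coefficients. For a curve, we take the circular $\beta$-ensemble as reference. The curve then enters only through a quadratic form in the power traces, whose matrix is the Grunsky matrix. This works at finite $N$ and needs no smoothness.

Several tools come from earlier work on the circle. Jiang and Matsumoto [7] compared moments of traces with Gaussian moments by means of Jack polynomials. Gorbunov [8] used these polynomials to prove the $H^{1/2}$ Szegő theorem on the circle for $\beta\le2$. Lambert [9] observed that $H^{1/2}$ is too weak a condition for linear statistics when $\beta=4$. We also use Johansson's change of variables [2], the model of Killip and Nenciu [10] in the form given in [11], the martingale studied by Chhaibi and Najnudel [12], and a random version of Kato's positive commutator argument [13].

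The paper is organized as follows. Section II carries out the reduction to the circle. Section III contains the main result and the proof of its positive parts. Section IV gives applications and the counterexamples, and Section V lists open problems. Two appendices prove a technical estimate on linear statistics.

## II. 2D Coulomb gas on a curve and power traces

Let $\Gamma$ be a rectifiable Jordan curve, rescaled to have capacity one. Let $\varphi(z)=z+\sum_{k\ge0}\varphi_kz^{-k}$ map $\{|z|>1\}$ conformally onto its exterior. Then $\varphi$ extends to a homeomorphism of the closures, $\varphi'$ is in the Hardy class of exponent one, and arc length is $|\varphi'|\,d\theta$ [18].

The test function $g$ is real, and $g\circ\varphi$ is integrable on the unit circle $\mathbb T$. Subtracting a constant, we assume that $g\circ\varphi$ has mean zero. We study

$$\mathcal Z_N=Z_N(\Gamma,g)/Z_N(\mathbb T,0).$$

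Put $\alpha=2/\beta$. Angle brackets denote the average over the circular ensemble, whose points $z_j=e^{i\theta_j}$ have density proportional to $\prod_{i<j}|z_i-z_j|^\beta$. We write $S[f]=\sum_jf(z_j)$ and $p_k=S[z^{-k}]$. Divided differences are written $u[z,w]=(u(z)-u(w))/(z-w)$. The Sobolev space $H^\sigma$ is defined by $\sum|k|^{2\sigma}|\hat f_k|^2<\infty$.

The Grunsky coefficients and the Grunsky matrix are defined by

$$\log\varphi[z,w]=-\sum_{k,l\ge1}a_{kl}z^{-k}w^{-l},\qquad \mathsf B=(\sqrt{kl}\,a_{kl})_{k,l\ge1}.$$

We use three known facts.

- One has $\|\mathsf B\|\le1$, with strict inequality exactly when $\Gamma$ is a quasicircle [14].
- For a quasicircle, $\mathsf B$ is Hilbert–Schmidt exactly when $\log\varphi'\in H^{1/2}$. These are the *Weil–Petersson* curves [15].
- Their Loewner energy is $I^L(\Gamma)=-12\log\det(I-\mathsf B\mathsf B^*)$ [15, 16].

Let $g_k$ be the coefficient of $z^{-k}$ in $g\circ\varphi$, and set

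$$\sum_{k\ge1}h_kz^{-k}=\sum_{k\ge1}g_kz^{-k}+\frac12\Big(1-\frac\beta2\Big)\log\varphi'(z),\qquad \mathbf y=\begin{pmatrix}\sqrt k\operatorname{Re}h_k\\ \sqrt k\operatorname{Im}h_k\end{pmatrix},\qquad \mathsf K=\begin{pmatrix}\operatorname{Re}\mathsf B&\operatorname{Im}\mathsf B\\ \operatorname{Im}\mathsf B&-\operatorname{Re}\mathsf B\end{pmatrix}.$$

The limit found in [5] for smooth data is

$$\mathcal Z_\infty=\exp\Big(\frac{I^L(\Gamma)}{24}+\frac2\beta\,\mathbf y^{t}(I+\mathsf K)^{-1}\mathbf y\Big).\tag{2}$$

It is well defined when $\Gamma$ is Weil–Petersson and $g\circ\varphi\in H^{1/2}$. In every other case we put $\mathcal Z_\infty=+\infty$.

The substitution $x_j=\varphi(z_j)$ in (1) gives

$$\mathcal Z_N=\langle|F|^2\rangle,\qquad F=\exp\Big(-\frac\beta4\sum_{k,l}a_{kl}p_kp_l+\sum_kh_kp_k\Big),\tag{3}$$

where $F$ is holomorphic for $|z_j|>1$ and radial boundary values are understood. As a formal series in the $p_k$, $F$ does not depend on $N$. Let $F_m$ be its part of degree $m$, where $\deg p_k=k$.

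Equip the polynomials in the $p_k$ with the $L^2$ norm $\|\cdot\|$ obtained by treating the $p_k$ as independent centred complex Gaussians with $\mathbb E|p_k|^2=\alpha k$. For formal series, put $\|F\|^2=\sum_m\|F_m\|^2$.

The normalized Jack functions $P_\lambda$ of parameter $\alpha$ form an orthonormal basis, and $P_\lambda$ is homogeneous of degree $|\lambda|$. By [17, Section VI.10] (see also [7]),

$$\langle P_\lambda\overline{P_\mu}\rangle=\delta_{\lambda\mu}\,\mathcal N_\lambda(N),\qquad \mathcal N_\lambda(N)=\prod_{(i,j)\in\lambda}\Big(1+\frac{1-\alpha}{N-i+j\alpha}\Big)\tag{4}$$

if $\lambda$ has at most $N$ rows. Otherwise $P_\lambda$ vanishes in $N$ variables, and we put $\mathcal N_\lambda(N)=0$.

**Lemma 1.** *Write $F=\sum_\lambda c_\lambda P_\lambda$. Then, in $[0,\infty]$,*

$$\mathcal Z_N=\sum_\lambda|c_\lambda|^2\mathcal N_\lambda(N),\qquad \mathcal Z_\infty=\sum_\lambda|c_\lambda|^2=\|F\|^2.$$

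*Proof.* Fix distinct $z_1,\dots,z_N\in\mathbb T$ and consider $\zeta\mapsto F(\zeta z_1,\dots,\zeta z_N)$ on $|\zeta|>1$. It is the product of the bounded functions $\varphi[\zeta z_i,\zeta z_j]^{\beta/2}$ for $i<j$, the Hardy functions $\varphi'(\zeta z_j)^{1/2}$, and outer functions coming from $g$. Hence it is in the Smirnov class.

By Smirnov's theorem [18], its mean square on $|\zeta|=1$ equals $\sum_m|F_m(z)|^2$, whether finite or not. Rotation invariance gives $\mathcal Z_N=\sum_m\langle|F_m|^2\rangle$, and (4) gives the first identity.

Let $F^{(n)}$ be obtained by setting $p_k=0$ for $k>n$, so that $\|F^{(n)}\|\uparrow\|F\|$. The number $\|F^{(n)}\|^2$ is a Gaussian integral over $\mathbb C^n$. In terms of the truncated matrices and vector, it is infinite if $\|\mathsf B_n\|=1$, and otherwise equals

$$\det(I-\mathsf B_n\mathsf B_n^*)^{-1/2}\exp\big(\alpha\,\mathbf y_n^t(I+\mathsf K_n)^{-1}\mathbf y_n\big)\ \ge\ \exp\big(\tfrac12\|\mathsf B_n\|_{HS}^2+\tfrac\alpha2|\mathbf y_n|^2\big).\tag{5}$$

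If the left side is bounded in $n$, then $\|\mathsf B\|<1$, $\mathsf B$ is Hilbert–Schmidt and $\mathbf y\in\ell^2$. This means that $\Gamma$ is Weil–Petersson and $g\circ\varphi\in H^{1/2}$. Conversely, under these conditions the left side tends to (2). ∎

**Lemma 2.** *For $\beta>2$ one has $\mathcal N_\lambda(N)\le r_N^{2|\lambda|}$, where $r_N=\exp\big(\beta(1+\log N)/4N\big)$. In particular, for any coefficients $f_k$,*

$$\Big\langle\exp\Big(2\operatorname{Re}\sum_kf_kp_k\Big)\Big\rangle\le\exp\Big(\alpha\sum_kk\,r_N^{2k}|f_k|^2\Big).\tag{6}$$

*Proof.* Since $\alpha<1$, we have $N-i+j\alpha\ge\alpha(N-i+1)$. Thus

$$\log\mathcal N_\lambda(N)\le\frac\beta2\sum_{i\le N}\frac{\lambda_i}{N-i+1}.$$

The $\lambda_i$ decrease and the weights increase. By Chebyshev's sum inequality, the sum is at most $|\lambda|(1+\log N)/N$. For (6), apply this bound and Lemma 1 with $\Gamma=\mathbb T$. ∎

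Finally, for a function $u(\theta)$ put

$$D_u=\sum_ju(\theta_j)\partial_{\theta_j},\qquad \operatorname{div}u=\sum_ju'(\theta_j)+\frac\beta2\sum_{i<j}\big(u(\theta_i)-u(\theta_j)\big)\cot\frac{\theta_i-\theta_j}2 .$$

For smooth $u$ and $G$, integration by parts gives the loop equation

$$\langle(D_u+\operatorname{div}u)\,G\rangle=0.\tag{7}$$

If $v(z)=zu(\theta)$, the identity $(z_i+z_j)/(z_i-z_j)=-i\cot\frac{\theta_i-\theta_j}2$ gives

$$\frac\beta2\sum_{i\ne j}v[z_i,z_j]+\sum_j\frac{dv}{dz}(z_j)=A_NS[u]-i\operatorname{div}u,\qquad A_N=1+\frac\beta2(N-1).\tag{8}$$

## III. Main result

Define

$$\sigma_\beta=\max\Big(\frac12,\ 1-\frac2\beta\Big).$$

**Theorem.** *Let $\beta>0$, and let $\Gamma$ and $g$ be as in Section II.*

*(i) One always has $\liminf\mathcal Z_N\ge\mathcal Z_\infty$. In particular $\mathcal Z_N\to\infty$ unless $\Gamma$ is Weil–Petersson and $g\circ\varphi\in H^{1/2}$.*

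*(ii) If $\beta\le2$, then $\mathcal Z_N$ is nondecreasing in $N$ and tends to $\mathcal Z_\infty$, with no further assumption.*

*(iii) If $\log\varphi'$ and $g\circ\varphi$ belong to $H^\sigma$ for some $\sigma>\sigma_\beta$, then $\mathcal Z_N\to\mathcal Z_\infty$.*

*(iv) Suppose that $\beta>4$ and $\frac12\le\sigma<\sigma_\beta$, or that $\beta=4$ and $\sigma=\frac12$. Then there is a Weil–Petersson curve of class $C^{1,\sigma}$, with $\log\varphi'\in H^\sigma$, for which $\mathcal Z_N$ is unbounded when $g=0$.*

**Remark.**

1. The exponent $\sigma_\beta$ is optimal for every $\beta$. For $\beta>4$ this is (iv). For $\beta\le4$, apply (i) to $\log\varphi'=\epsilon\sum_{j\ge1}2^{-j/2}z^{-2^j}$ with $\epsilon$ small. This function is in $H^\sigma$ for all $\sigma<\frac12$ but not in $H^{1/2}$.
2. By the Kellogg–Warschawski theorem, (iii) covers curves of class $C^{1,\sigma}$ and test functions of class $C^\sigma$ whenever $\sigma>\sigma_\beta$. Thus $C^2$ curves are admissible at all temperatures. The counterexamples show that this Hölder exponent is also optimal.
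3. For $\beta=2$ and $g=0$, part (ii) is Johansson's theorem [3]. For $\Gamma=\mathbb T$ it is the limit theorem of [8].
4. For $\beta>2$ the truncated pair correlation of the gas has an oscillating tail of size $x^{-4/\beta}$ [19]. It ceases to be absolutely integrable at $\beta=4$, and the counterexamples are corrugated at the wavelength of this oscillation. This explains the threshold but is not used in the proof.
5. The theorem does not decide the endpoint $\sigma=\sigma_\beta$ when $2<\beta<4$ or $\beta>4$.

We now prove (i)–(iii). Part (iv) is proved in Section IV.C.

For fixed $\lambda$, (4) shows that $\mathcal N_\lambda(N)\to1$. So (i) follows from Lemma 1 and Fatou's lemma. If $\beta\le2$, each factor in (4) lies in $(0,1]$ and is nondecreasing in $N$. So (ii) follows by monotone convergence.

For (iii) we may assume $\beta>2$ and $\sigma_\beta<\sigma<1$. By (i), it is enough to prove $\limsup\mathcal Z_N\le\mathcal Z_\infty$. We smooth the curve slightly above the interparticle scale, apply Lemma 2 to the smoothed curve, and reduce the error to a linear statistic.

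### A. Local estimates

Fix a small $\delta>0$, take $N$ large, and put $L=\lceil N^{1-\delta}\rceil$. Constants $C,c>0$ are independent of $N$. We write $X\lesssim Y$ if $X\le CN^{\kappa\delta}Y$ with an absolute constant $\kappa$. For a random variable put

$$\|X\|_*=\sup_{p\ge2}\|X\|_{L^p}/p .$$

If $\|X_N\|_*\to0$, then $\langle e^{q|X_N|}\rangle\to1$ for every $q$.

Divide $\mathbb T$ into $L$ equal arcs $I_a$ with centres $\zeta_a$. Let $n_a$ be the number of particles in $I_a$, and let $n_{\max}=\max_an_a$. For a function on $\mathbb T$ put $|u|_\sharp^2=\sum_a\sup_{I_a}|u|^2$. The fundamental theorem of calculus gives

$$|u|_\sharp^2\le C\big(L\|u\|_2^2+\|u\|_2\|u'\|_2\big).\tag{9}$$

Treating adjacent and non-adjacent arcs separately, we also get

$$\sum_{i,j}|u[z_i,z_j]|^2\le Cn_{\max}^2\big(|u'|_\sharp^2+L^2|u|_\sharp^2\big),\tag{10}$$

where the diagonal terms are read as $|u'|^2$.

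Consider the rescaled Poisson kernel

$$Q_a(z)=L^{-1}\sum_{k\in\mathbb Z}e^{-|k|/L}(z/\zeta_a)^k,$$

which is comparable to $(1+L^2|z-\zeta_a|^2)^{-1}$. Put $\xi_a=S[Q_a]-N/L$. Call $I_a$ *bad* if $|\xi_a|>N/2L$, and *good* otherwise. Let $H=\sum_{a\text{ bad}}\xi_a^2$.

**Lemma 3.** *One has $\|H\|_*\le C$. Good arcs satisfy $n_a\le CN^\delta$, and $\sum_{a\text{ bad}}(1+n_a)^2\le CH$. In particular $\|n_{\max}^2\|_*\lesssim1$.*

*Proof.* Apply (6) to $\sum_at_a\xi_a$, and use Parseval's identity on each block of $L$ consecutive frequencies. Since $r_N^2\le e^{1/L}$, this gives $\langle e^{\sum t_a\xi_a}\rangle\le e^{C|t|^2}$.

Averaging over a Gaussian vector $t$, we get $\langle\exp(c\sum_{a\in E}\xi_a^2)\rangle\le2^{|E|}$ for every set $E$ of arcs. Summing over the possible sets of bad arcs,

$$\langle e^{cH/2}\rangle\le\sum_E2^{|E|}e^{-c|E|N^2/8L^2}\le2 .$$

The other claims follow from $n_a\le CS[Q_a]$. ∎

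The following estimate is proved in the appendices.

**Proposition 4.** *Let $\beta>2$ and $K\ge L$. If $f$ is a real trigonometric polynomial with frequencies in $K\le|k|\le2K$, then $\|S[f]\|_*\lesssim K^{\sigma_\beta}\|f\|_2$, uniformly in $K$ and $f$.*

### B. The smoothed curve

Let $\varphi_\circ$ and $g_\circ$ be obtained from $\varphi$ and $g\circ\varphi$ by deleting the frequencies $|k|\ge L$. Let $F_\circ$ be the corresponding function (3), with Grunsky coefficients $a^\circ_{kl}$.

Put $r=e^{1/L}\ge r_N$. Let $\tilde F$ correspond to $\tilde\varphi(z)=r\varphi_\circ(z/r)$ and to the coefficients $r^kg_k$, $k<L$. Then $\tilde a_{kl}=r^{k+l}a^\circ_{kl}$, and $(\tilde F^s)_m=r^m(F_\circ^s)_m$ for every power $s$.

The series $\sum_{k,l\ge0}c_{kl}z^{-k}w^{-l}$ with

$$\sum\big((k+1)(l+1)\big)^{\sigma+1/2}|c_{kl}|^2<\infty$$

form a Banach algebra, because $\sigma+\frac12>1$. Its spectrum is $\{|z|,|w|\ge1\}$, including infinity. The function

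$$\varphi[z,w]=1-\sum_{k,l\ge1}\varphi_{k+l-1}z^{-k}w^{-l}$$

belongs to this algebra, since $\varphi'\in H^\sigma$. It is invertible, since $\varphi$ is injective and $\varphi'$ is continuous and nowhere zero.

By dominated convergence, both $\varphi_\circ[\cdot,\cdot]$ and $\tilde\varphi[\cdot,\cdot]$ tend to $\varphi[\cdot,\cdot]$ in the algebra. They are therefore bounded away from zero, so the definitions above make sense. Taking logarithms of the quotients, we get $\tilde{\mathsf B}\to\mathsf B$ in Hilbert–Schmidt norm. The same argument in the algebra $H^\sigma$ gives $\tilde{\mathbf y}\to\mathbf y$ in $\ell^2$.

Take $s>1$ with $s\|\mathsf B\|<1$. Lemma 2 and the Gaussian formula (5) give

$$\langle|F_\circ|^{2s}\rangle\le\|\tilde F^s\|^2\longrightarrow\|F^s\|^2,\qquad \lim_{s\downarrow1}\|F^s\|^2=\mathcal Z_\infty .$$

Call a sequence $X_N$ *negligible* if $\limsup\langle e^{qX_N}\rangle\le1$ for all $q>0$. A sum of two negligible sequences is negligible. By Hölder's inequality, (iii) will follow if $R=\log|F/F_\circ|^2$ is negligible.

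### C. The remainder

Put $\psi=\varphi-\varphi_\circ$, $v=\psi/\varphi_\circ'$, $u=v/z$ and $\epsilon=L^{1/2-\sigma}$. Apply (9) to the dyadic pieces of $\psi$ and to $\varphi_\circ''$. This gives

$$|\psi'|_\sharp+L|\psi|_\sharp+L^{-1}|\varphi_\circ''|_\sharp\le C\epsilon,\qquad\text{and hence}\qquad|u'|_\sharp+L|u|_\sharp\le C\epsilon .\tag{11}$$

The remainder is

$$R=\frac\beta2\sum_{i\ne j}\log\Big|1+\frac{\psi[z_i,z_j]}{\varphi_\circ[z_i,z_j]}\Big|+S\Big[\log\Big|1+\frac{\psi'}{\varphi'_\circ}\Big|\Big]+S[g\circ\varphi-g_\circ].$$

We use $\log|1+x|\le\operatorname{Re}x+|x|^2/2$ and bound the quadratic terms by (10). In the linear terms we insert

$$\frac{\varphi_\circ'(z)}{\varphi_\circ(z)-\varphi_\circ(w)}=\frac1{z-w}+\partial_z\log\varphi_\circ[z,w]$$

and apply (8). The result is

$$R\le S[f]+\operatorname{div}(\operatorname{Im}u)+\beta\,|S[vU]|+C\,S\big[|v\varphi_\circ''|\big]+Cn_{\max}^2\epsilon^2,\tag{12}$$

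where

$$f=A_N\operatorname{Re}u+g\circ\varphi-g_\circ,\qquad U(z)=\sum_i\partial_z\log\varphi_\circ[z,z_i]=\sum_kk\,z^{-k-1}\sum_la^\circ_{kl}p_l .$$

We show that every term of (12) is negligible once $\delta$ is small enough.

*The last two terms.* By (11) they are at most $C(n_{\max}+n_{\max}^2)\epsilon^2$. Lemma 3 applies.

*The term containing $U$.* By (6),

$$\Big\|\,\Big|\sum_la^\circ_{kl}p_l\Big|^2\Big\|_*\le Cr^{-2k}\sum_ll\,|\tilde a_{kl}|^2 .$$

Since $(Lk+k^3/L)r^{-2k}\le CL^2$, (9) gives $\|\,|U|_\sharp^2\|_*\le CL^2\|\tilde{\mathsf B}\|_{HS}^2\le CL^2$. Therefore

$$|S[vU]|\le n_{\max}|v|_\sharp|U|_\sharp\le C\epsilon\,\big(n_{\max}^2+L^{-2}|U|_\sharp^2\big)$$

has $*$-norm $\lesssim\epsilon$.

*The divergence term.* Put $\tau=\operatorname{Im}u$ and fix $q>0$. By (11), the map $\theta\mapsto\theta+2q\tau(\theta)$ is a $C^1$ diffeomorphism of the circle. Apply it to every particle and expand the logarithms of the Jacobian and of the Vandermonde factors. By (10),

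$$1=\big\langle\exp\big(2q\operatorname{div}\tau+O(n_{\max}^2\epsilon^2)\big)\big\rangle .$$

The Cauchy–Schwarz inequality gives $\langle e^{q\operatorname{div}\tau}\rangle^2\le\langle e^{Cn_{\max}^2\epsilon^2}\rangle\to1$.

*The linear statistic.* The function $u$ is holomorphic in $|z|>1$ and is $O(z^{-L})$ at infinity. So $f$ has only frequencies $|k|\ge L$. By (11), $\|u'\|_2\le CL^{-\sigma}$. The dyadic piece $f_K$, for $K=L,2L,4L,\dots$, thus satisfies

$$\|f_K\|_2\le CNK^{-1}L^{-\sigma}+CK^{-\sigma}\lesssim K^{-\sigma}.$$

Proposition 4 gives $\|S[f]\|_*\lesssim\sum_KK^{\sigma_\beta-\sigma}\lesssim L^{\sigma_\beta-\sigma}$. This tends to zero for small $\delta$, which proves (iii). ∎

## IV. Applications to particular curves and temperatures

### A. Linear statistics

Assume either that $\beta\le2$ and $\mathcal Z_\infty<\infty$, or the hypotheses of (iii). Replace $g$ by $tg$ and divide by the case $t=0$. The Laplace transforms converge, so $\sum_jg(x_j)$, for the gas on $\Gamma$, converges to a Gaussian. Its variance is

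$$\frac4\beta\,\mathbf g^t(I+\mathsf K)^{-1}\mathbf g,\qquad \mathbf g=\big(\sqrt k\operatorname{Re}g_k,\ \sqrt k\operatorname{Im}g_k\big).$$

For $\beta=1$ and $\beta=2$, in particular, this central limit theorem holds on every Weil–Petersson curve and for every $g$ with $g\circ\varphi\in H^{1/2}$.

### B. Ellipses and the one-cut limit

As a check on the constants, take $\varphi(z)=z+b/z$ with $0<b<1$. Then $\mathsf B=\operatorname{diag}(b^k)$, and the statistic with $g\circ\varphi=2\cos k\theta$ has limiting variance $4k/\big(\beta(1+b^k)\big)$.

As $b\to1$ the ellipse collapses onto $[-2,2]$, and this variance tends to $2k/\beta$. For $k=1,2$ we recover the values $2/\beta$ and $4/\beta$ found in [1] for the first two traces.

### C. The case $\beta\ge4$: proof of (iv)

We first show that, for the parameters in (iv),

$$N^{-2\sigma}\langle|p_N|^2\rangle\to\infty .\tag{13}$$

For $\beta=4$ this follows from the known bound $\langle|p_N|^2\rangle\ge cN\log N$ [7].

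For $\beta>4$, use the elementary symmetric function $e_N$. It is a multiple of $P_{(1^N)}$, it has modulus one on $\mathbb T^N$, and it contains $p_N$ with coefficient $\pm1/N$. By (4),

$$|\langle p_N\overline{e_N}\rangle|=\alpha\,\mathcal N_{(1^N)}(N)=\alpha\prod_{j=1}^N\frac j{j-1+\alpha}\ge cN^{1-\alpha},$$

and (13) follows from the Cauchy–Schwarz inequality.

Consider the Banach space of series $\psi=\sum_{k\ge1}\psi_kz^{-k}$ with norm $\sum k^{1+\sigma}|\psi_k|$. Let $\mathcal U$ be its open ball of radius $1/4$. For $\psi\in\mathcal U$, the map $\varphi=z+\psi$ satisfies $|\varphi[z,w]-1|<1/4$. It therefore defines a $C^{1,\sigma}$ Jordan curve. The logarithmic series converges in the Wiener algebra with weight $(1+|k|)^\sigma$, so $\log\varphi'\in H^\sigma$ and the curve is Weil–Petersson.

Take $g=0$. The function $F$ depends holomorphically on $\psi$, so $\mathcal Z_N(\psi)$ is continuous and plurisubharmonic on $\mathcal U$.

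Suppose that $\sup_N\mathcal Z_N(\psi)<\infty$ for every $\psi\in\mathcal U$. By Baire's theorem, $\sup_N\mathcal Z_N\le C$ on some ball of centre $\psi_0$ and radius $\rho$ inside $\mathcal U$.

We move this bound to the origin. Put $\psi^\zeta(z)=\zeta\psi(z/\zeta)$ for $|\zeta|\le1$. For $|\zeta|=1$ this operation is an isometry, and it only rotates the curve. If $\psi$ has norm less than $\rho$, the subharmonic function $\zeta\mapsto\mathcal Z_N(\psi_0^\zeta+\psi)$ is therefore at most $C$ on $|\zeta|=1$. Evaluating at $\zeta=0$ gives $\mathcal Z_N(\psi)\le C$.

Now take $\psi=tz^{1-N}$ with $|t|=\rho N^{-1-\sigma}$, and let $\dot F=\partial_tF|_{t=0}$. Parseval's identity in $t$ gives

$$\langle|\dot F|^2\rangle\le CN^{2+2\sigma}.$$

By (8), $2\dot F=A_Np_N-i\operatorname{div}(z^{-N})$. By (7),

$$2\langle\dot F\,\overline{p_N}\rangle=A_N\langle|p_N|^2\rangle-N^2 .$$

Since $\sigma\ge\frac12$, (13) shows that the first term dominates. Hence $\langle|\dot F|^2\rangle\ge cN^2\langle|p_N|^2\rangle$ for large $N$. The two bounds on $\langle|\dot F|^2\rangle$ contradict (13). ∎

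## V. Conclusions

We have transferred the gas on a curve to the circular ensemble, where the support enters only through a generating function for the power traces. For $\beta\le2$ this gives necessary and sufficient conditions for the Loewner energy formula. For all $\beta$ it gives the optimal regularity exponent, which starts to depend on the temperature at $\beta=4$.

Some questions remain. We expect the formula to hold on every Weil–Petersson curve when $2<\beta<4$, but the powers of $N^\delta$ lost in Section III prevent us from reaching this endpoint. For curves with corners, part (i) shows that $\mathcal Z_N$ diverges at every temperature, and it would be interesting to find the rate. Jordan arcs, whose natural reference is an ensemble on an interval, require a substitute for the holomorphic factorization (3).

## Appendix A: Proof of Proposition 4

### 1. Frequencies $K\ge N^{1+4\delta}$

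Here we integrate by parts repeatedly along local translations. Choose a smooth partition of unity $\rho_a$, supported in the dilated arcs $2I_a$. Choose smooth $\chi_a$ equal to one on $2I_a$ and supported in $3I_a$. All $i$-th derivatives may be taken to be $O(L^i)$. Put

$$D_a=D_{\chi_a},\qquad s_a=\operatorname{div}\chi_a,\qquad m_a(z)=(1+L^2|z-\zeta_a|^2)^{-1/2},\qquad M_a=S[m_a].$$

The kernel $(\chi_a(\theta)-\chi_a(\theta'))\cot\frac{\theta-\theta'}2$ is smooth. Its derivatives of order $i$ are $O\big(L^{i+1}m_a(e^{i\theta})m_a(e^{i\theta'})\big)$, as one sees by considering separately whether both points lie in $4I_a$. Hence

$$|D_a^iM_a|\le C_iL^iM_a,\qquad|D_a^is_a|\le C_iL^{i+1}(M_a+M_a^2).$$

Let $\omega$ be a smooth cutoff equal to one on $[0,1]$ and to zero on $[2,\infty)$. Define

$$\omega_{a,i}=(D_a+s_a)^i\,\omega(M_a/N^{2\delta}).$$

Then $|\omega_{a,i}|\le C_iN^{(1+3\delta)i}$, and $\omega_{a,i}=0$ when $M_a>2N^{2\delta}$.

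Fix an integer $J\ge1/\delta$. Let $\tilde f$ be the $J$-fold antiderivative of $f$ with mean zero, and put $f_{a,i}=(\rho_a\tilde f)^{(J-i)}$ for $0\le i\le J$. Then

$$\sum_af_{a,0}=f,\qquad D_aS[f_{a,i}]=S[f_{a,i-1}].$$

By (9), $\sup|f_{a,i}|\le K^{-i}b_a$ for numbers $b_a$ with $|b|^2=\sum b_a^2\le CK\|f\|_2^2$.

Define $V_a=\sum_{i=1}^J(-1)^{i-1}S[f_{a,i}]\,\omega_{a,i-1}$. The sum telescopes under $D_a+s_a$:

$$(D_a+s_a)V_a=S[f_{a,0}]\,\omega_{a,0}+(-1)^{J-1}S[f_{a,J}]\,\omega_{a,J}.$$

The last term is $O(N^{2\delta-1}b_a)$. Therefore $S[f]=\sum_a(D_a+s_a)V_a+E$, with

$$|E|\le C|b|+|b|\sum_{a:\,M_a>N^{2\delta}}\#\{j:z_j\in2I_a\}.$$

Good arcs contribute at most $CN^\delta\log N$ to each $M_a$. Bad arcs contribute at most $CH\log N$ to $\sum_aM_a$. So at most $H$ indices have $M_a>N^{2\delta}$, and Lemma 3 gives $\|E\|_*\lesssim|b|$.

Next, $|V_a|\lesssim b_a/K$, and $|D_aS[f]|\lesssim\sup_{3I_a}|f'|$ wherever $V_a\ne0$. Thus $|\sum_aV_aD_aS[f]|\le W$ for a deterministic $W\lesssim K\|f\|_2^2$. For even $p$, the loop equation (7) yields

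$$\|S[f]\|_{L^p}^p\le pW\|S[f]\|_{L^p}^{p-2}+\|E\|_{L^p}\|S[f]\|_{L^p}^{p-1}.$$

Hence $\|S[f]\|_{L^p}\le\sqrt{pW}+\|E\|_{L^p}$, and so $\|S[f]\|_*\lesssim K^{1/2}\|f\|_2$.

### 2. Frequencies $L\le K\le N^{1+4\delta}$

Let $\eta,\gamma_0,\gamma_1,\dots$ be independent and rotation invariant, with $|\eta|=1$ and

$$\mathbb P(|\gamma_k|^2>t)=(1-t)^{\beta(k+1)/2},\qquad 0\le t\le1.$$

Define Blaschke products by

$$\Theta_0(w)=w,\qquad\Theta_{k+1}=w\,\frac{\Theta_k-\bar\gamma_k}{1-\gamma_k\Theta_k},\qquad\Theta=\eta\,\Theta_{N-1}.$$

The theorem of Killip and Nenciu [10], read through the Schur algorithm (compare [11]), says that

$$\mathcal C(w):=\frac{1+\Theta(w)}{1-\Theta(w)}=\sum_j\frac{G_j}{G_1+\dots+G_N}\,\frac{z_j+w}{z_j-w}.$$

Here the $z_j$ form the circular ensemble, and the $G_j$ are independent $\mathrm{Gamma}(\beta/2)$ variables, independent of the $z_j$. Clearing the denominator of $\Theta$, we obtain

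$$-\sum_k\frac{p_kw^k}k=Y(w)+\log(1-\Theta(w)),\qquad Y=\sum_{k\le N-2}\log(1-\gamma_k\Theta_k).\tag{14}$$

Write $f=2\operatorname{Re}\sum f_kz^{-k}$ and $c=-\sum kf_kz^{-k}$, so that $\|c\|_2\le2K\|f\|_2$. Let $\mathcal L(G)=\int cG\,d\theta/2\pi$. Then $S[f]$ is $2\operatorname{Re}\mathcal L$ applied to (14).

*The term $Y$.* For $N'>N$, consider (14) with $N'$ particles. By rotation invariance, $Y$ is its conditional expectation given $\gamma_0,\dots,\gamma_{N-2}$. Apply Jensen's inequality and (6), and let $N'\to\infty$. This gives $\|\mathcal L(Y)\|_*\le CK^{1/2}\|f\|_2$.

*Low powers of $\Theta$.* Write $-\log(1-\Theta)=\sum_{m\le m_0}\Theta^m/m+T$, with $m_0=\lceil N^{20\delta}\rceil$. Appendix B proves

$$\|\mathcal L(\Theta^m)\|_*\le Cm^6N^{\sigma_\beta-1}\log N\,\|c\|_2 .\tag{15}$$

These terms therefore contribute $\lesssim K^{\sigma_\beta}\|f\|_2$.

*The tail $T$.* Move the contour in $\mathcal L(T)$ to $w=e^{-1/K+i\theta}$. This changes the $L^2$ norm of $c$ by a bounded factor. Let

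$$\mathcal B=\{\theta:1-|\Theta(w)|^2<N^{-19\delta}\}.$$

Outside $\mathcal B$ we have $|T|\le N^{-1}$. Everywhere $|T|\le C\log N$, because $|\Theta(w)|\le|w|$. Thus

$$|\mathcal L(T)|\le CK\|f\|_2\big(N^{-1}+|\mathcal B|^{1/2}\log N\big).$$

It remains to prove $\|N|\mathcal B|\|_*\lesssim1$. For this we use

$$1-|\Theta|^2=\frac{4\operatorname{Re}\mathcal C}{|1+\mathcal C|^2}.$$

We may assume that $\beta N/4\le\sum G_j\le\beta N$. Indeed, the complementary event has probability at most $2e^{-cN}$ and contributes $O(1)$ to the norm.

Call a good arc *thin* if $\sum_jG_jQ_a(z_j)<1$. Recall that $\sum_aQ_a\le C$, and that $S[Q_a]\ge N/2L$ for good arcs. Given the particles, the probability that all arcs of a set $E$ of good arcs are thin is at most

$$e^{|E|}\prod_j\Big(1+\sum_{a\in E}Q_a(z_j)\Big)^{-\beta/2}\le e^{-c|E|N^\delta}.$$

Summing over $E$ shows that the number of thin arcs has bounded $*$-norm. If $e^{i\theta}$ lies in an arc that is neither bad nor thin, comparison of the Poisson kernels gives

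$$\operatorname{Re}\mathcal C(w)\ge cL^2/(KN)\ge cN^{-6\delta}.$$

For the upper bound, $|\mathcal C(w)|\le CN^{-1}\sum_jG_j/|z_j-w|$. The particles in good arcs with $G_j\le\log^2N$ contribute $O(N^{5\delta}\log^2N)$. The other particles have total weight

$$W'\le CH\log^2N+\sum_jG_j\mathbf 1_{\{G_j>\log^2N\}},\qquad\|W'\|_*\lesssim1 .$$

By Markov's inequality in $\theta$, they contribute $O(1)$ outside a set of measure $CW'N^{-1}\log N$.

Outside this set and the bad and thin arcs, we have $1-|\Theta|^2\ge cN^{-18\delta}$. This proves $\|N|\mathcal B|\|_*\lesssim1$, and with it Proposition 4. ∎

## Appendix B: Proof of (15)

Normalize $\|c\|_2=1$. The factor $\eta^m$ may be dropped. On the unit circle,

$$\Theta_{k+1}=z\,\Theta_ke^{i\varepsilon_k},\qquad\varepsilon_k=-2\arg(1-\gamma_k\Theta_k),$$

and

$$e^{im\varepsilon_k}=1+m\big(\gamma_k\Theta_k-\overline{\gamma_k\Theta_k}\big)+O(m^2|\gamma_k|^2).\tag{16}$$

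Given $\gamma_0,\dots,\gamma_{k-1}$, the law of $\varepsilon_k(\theta)$ is symmetric and depends neither on these variables nor on $\theta$. It satisfies

$$\mathbb E\varepsilon_k^2\ge2\,\mathbb E|\gamma_k|^2=\frac{2\alpha}{k+1+\alpha},\qquad\mathbb E\varepsilon_k^4\le\frac C{(k+1)^2}.$$

So the numbers $\lambda_k=\mathbb Ee^{im\varepsilon_k}\in[-1,1]$ obey $0\le\lambda_k\le1-\alpha/k+Cm^4/k^2$ for $k\ge Cm^4$. Consequently

$$\Lambda_k=\prod_{j=k}^{N-2}\lambda_j\qquad\text{satisfies}\qquad|\Lambda_k|\le Cm^4\Big(\frac{k+1}N\Big)^\alpha .$$

The sequence

$$X_k=\Lambda_k\int c\,z^{m(N-1-k)}\Theta_k^m\,\frac{d\theta}{2\pi}$$

is a martingale, with $|X_0|\le Cm^4N^{-\alpha}$ and $X_{N-1}=\mathcal L(\Theta_{N-1}^m)$.

Put $u_k^\pm=c\,z^{m(N-1-k)}\Theta_k^{m\pm1}$, and let $\mu_k^\pm$ be its mean over the circle. By (16),

$$X_{k+1}-X_k=\Lambda_{k+1}\big(m\gamma_k\mu_k^+-m\bar\gamma_k\mu_k^-+d_k\big),$$

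where $d_k$ is a martingale difference with $|d_k|\le Cm^2\big(|\gamma_k|^2+(k+1)^{-1}\big)$.

We estimate the sum of the increments over a dyadic block $n\le k+1<2n$. On this block $\mathbb P(|\gamma_k|>x)\le e^{-\beta nx^2/2}$. Bernstein's inequality for martingales gives

$$\Big\|\sum\Lambda_{k+1}d_k\Big\|_*\le Cm^6(n/N)^\alpha n^{-1/2}.$$

For the linear terms we need the fact that $\sum|\mu_k^\pm|^2$ is of order $m^2$, although the block has $n$ terms. This is the positive commutator step. We have $\|u_k^+\|_2=1$ and

$$u_{k+1}^+=z\,u_k^+e^{i(m+1)\varepsilon_k}.$$

Let $\mathsf P$ be the projection onto strictly positive frequencies. Multiplication by $z$ increases $\|\mathsf Pu_k^+\|_2^2$ by exactly $|\mu_k^+|^2$. By (16),

$$\|\mathsf Pu_{k+1}^+\|_2^2=\|\mathsf Pu_k^+\|_2^2+|\mu_k^+|^2+\operatorname{Re}(\gamma_k\nu_k)+O(m^2|\gamma_k|^2),$$

where $\nu_k$ depends only on $\gamma_0,\dots,\gamma_{k-1}$ and $|\nu_k|\le Cm$. The squared norms lie in $[0,1]$. Summing over the block therefore gives

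$$V:=\sum|\mu_k^+|^2\le1+\Big|\sum\gamma_k\nu_k\Big|+Cm^2\sum|\gamma_k|^2,\qquad\text{so}\qquad\|V\|_*\le Cm^2 .$$

The same holds for $\mu_k^-$, using the projection onto negative frequencies.

For deterministic $|t_k|\le1$, the exponential supermartingale inequality for sub-Gaussian increments gives

$$\mathbb P\Big(\Big|\sum t_k\gamma_k\mu_k^+\Big|>\frac{mx}{\sqrt n}\Big)\le\mathbb P(V>m^2x)+4e^{-x/C}\le Ce^{-x/C},$$

and likewise for the other sign. The whole block thus has $*$-norm at most $Cm^6(n/N)^\alpha n^{-1/2}$.

There are $O(\log N)$ blocks, and

$$\max_{1\le n\le N}(n/N)^\alpha n^{-1/2}=\max(N^{-\alpha},N^{-1/2})=N^{\sigma_\beta-1}.$$

This proves (15). ∎

## References

[1] F. D. Cunden, F. Mezzadri and P. Vivo, *A unified fluctuation formula for one-cut β-ensembles of random matrices*, arXiv:1504.03526.

[2] K. Johansson, *On Szegő's asymptotic formula for Toeplitz determinants and generalizations*, Bull. Sci. Math. 112 (1988).

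[3] K. Johansson, *Strong Szegő theorem on a Jordan curve*, in Toeplitz Operators and Random Matrices, Birkhäuser (2022).

[4] P. Wiegmann and A. Zabrodin, *Dyson gas on a curved contour*, J. Phys. A 55 (2022).

[5] K. Courteaut and K. Johansson, *Partition function for the 2d Coulomb gas on a Jordan curve*, Ann. Fenn. Math. 50 (2025).

[6] K. Johansson and T. Wolfs, *Limit theorems for Coulomb gases on a Jordan curve in an external potential*, arXiv:2609.20675.

[7] T. Jiang and S. Matsumoto, *Moments of traces of circular beta-ensembles*, Ann. Probab. 43 (2015).

[8] S. M. Gorbunov, *Gessel-type expansion for the circular β-ensemble and central limit theorem for the sine-β process for β ≤ 2*, preprint.

[9] G. Lambert, *Mesoscopic central limit theorem for the circular β-ensembles and applications*, arXiv:1902.06611.

[10] R. Killip and I. Nenciu, *Matrix models for circular ensembles*, Int. Math. Res. Not. (2004).

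[11] R. Killip and M. Stoiciu, *Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles*, Duke Math. J. 146 (2009).

[12] R. Chhaibi and J. Najnudel, *On the circle, Gaussian multiplicative chaos and beta ensembles match exactly*, arXiv:1904.00578.

[13] T. Kato, *Smooth operators and commutators*, Studia Math. 31 (1968).

[14] Ch. Pommerenke, *Univalent Functions*, Vandenhoeck & Ruprecht (1975).

[15] L. A. Takhtajan and L.-P. Teo, *Weil–Petersson metric on the universal Teichmüller space*, Mem. Amer. Math. Soc. 183 (2006).

[16] Y. Wang, *Equivalent descriptions of the Loewner energy*, Invent. Math. 218 (2019).

[17] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford (1995).

[18] P. L. Duren, *Theory of $H^p$ Spaces*, Academic Press (1970).

[19] T. Assiotis, *BKT transition for* $\mathsf{Sine}_\beta$, arXiv:2610.13484.
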